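\documentclass[11pt, a4paper, oneside]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\DI}{D^{\mathrm I}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\spn}{\operatorname{span}}

\begin{document}
\title[Proper holomorphic maps from Siegel domains]{Existence and rigidity of proper holomorphic maps from Siegel domains to bounded symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32H35, 32M15; Secondary 52A20, 14P10}

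\begin{abstract}
Let $C\subset\R^n$ be an open convex cone whose closure contains no line. We prove that the tube domain $\R^n+iC$ admits a proper holomorphic map to a bounded symmetric domain $\Omega$ if and only if $C$ is a linear section of the symmetric cone of $\Omega$. Nothing is assumed about the codimension, the boundary regularity of the map or the symmetry of $C$. In particular, the tube maps properly to some bounded symmetric domain if and only if $C$ is spectrahedral. For cones without facets, we give an existence criterion for maps from Siegel domains of the second kind to type-$\mathrm I$ domains. For such cones we also extend Tsai's rigidity theorem, the rank of the source being replaced by the algebraic degree of $\partial C$.
\end{abstract}

\maketitle

\section{Introduction}
Tsai \cite{Tsai} showed that a proper holomorphic map from an irreducible bounded symmetric domain of rank $r\ge2$ to a bounded symmetric domain cannot lower the rank, and is totally geodesic if it preserves the rank. For targets of higher rank, Tu \cite{Tu} and Mok \cite{Mok} excluded proper maps between certain type-$\mathrm I$ domains, and Ng \cite{Ng} and Kim-Zaitsev \cite{KZ} obtained rigidity theorems. Chan \cite{Chan} proved that every proper holomorphic map $\DI_{p,q}\to\DI_{p',q'}$ with $p\ge q\ge2$ and $q'<\min\{2q-1,p\}$ is of diagonal type. Later, Kim-Mok-Seo \cite{KMS} treated targets of rank less than $2r-1$ for most pairs of classical types, and Kim \cite{Kim} proved rationality results for maps with a $C^2$ extension to the Shilov boundary. Each of these results either restricts the target or assumes boundary regularity, and each relies on the symmetry of the source. In this article we ask when a proper holomorphic map exists at all, and we make none of these assumptions.

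By a \emph{cone} we mean a nonempty open convex cone $C\subset\R^n$ whose closure contains no line. A \emph{facet} of $C$ is a face of $\overline C$ of dimension $n-1$. Let $H$ be a $\C^n$-valued Hermitian form on $\C^l$ with $H(w,w)\in\overline C\smallsetminus\{0\}$ for $w\neq0$. The \emph{tube domain} and the \emph{Siegel domain} are
\[ T_C:=\R^n+iC,\qquad D(C,H):=\{(z,w)\in\C^n\times\C^l:\im z-H(w,w)\in C\}. \]
Every bounded symmetric domain $\Omega$ is biholomorphic to a Siegel domain over a symmetric cone $C_\Omega$. For
\[ \DI_{p,q}:=\{Z\in M(p,q;\C):I_q-Z^*Z>0\},\qquad p\ge q, \]
this is the cone of positive definite Hermitian $q\times q$ matrices. For the type-$\mathrm{III}$ domain $D^{\mathrm{III}}_q$ it is the cone of positive definite real symmetric $q\times q$ matrices.

We call $C$ a \emph{linear section} of a cone $C'$ if $C=L^{-1}(C')$ for some linear map $L$. Such an $L$ is injective, and its complexification embeds $T_C$ properly in every Siegel domain over $C'$. A \emph{Hermitian pencil of size $k$ for $C$} is a linear map $L$ from $\R^n$ to the Hermitian $k\times k$ matrices such that $C=\{y:L(y)>0\}$. A cone that has one is called \emph{spectrahedral}.

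Kaup-Matsushima-Ochiai \cite{KMO} proved that biholomorphic Siegel domains are linearly equivalent. In positive codimension there are many nonlinear proper maps. For instance, if $f$ is a proper map to a type-$\mathrm I$ domain, so is $\operatorname{diag}(f,g)$ for any holomorphic map $g$ to another one. This suggests the following question.

\begin{problem}\label{prob}
Can $T_C$ be mapped properly and holomorphically to a bounded symmetric domain when it cannot be so mapped linearly?
\end{problem}

Our main result answers Problem \ref{prob} for all cones and all targets, including reducible and exceptional ones.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $C$ be a cone and $\Omega$ a bounded symmetric domain. There exists a proper holomorphic map $T_C\to\Omega$ if and only if $C$ is a linear section of $C_\Omega$.
\end{theorem}

A symmetric cone is spectrahedral, being the set on which the multiplication operator of its Jordan algebra is positive definite. We therefore obtain a complex-analytic characterization of linear matrix inequalities.

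\begin{corollary}\label{cor:spec}
The tube $T_C$ admits a proper holomorphic map to some bounded symmetric domain if and only if $C$ is spectrahedral. It admits one to $\DI_{p,q}$, $p\ge q$ {\rm(}resp.\ to $D^{\mathrm{III}}_q${\rm)}, if and only if $C$ has a Hermitian {\rm(}resp.\ real symmetric{\rm)} pencil of size $q$.
\end{corollary}

\begin{remark}\text{}
\begin{enumerate}
\item By Helton-Vinnikov \cite{HV}, the spectrahedral cones in $\R^3$ are exactly the hyperbolicity cones. Thus the tube over $\{y_1^4+y_2^4<y_3^4,\ y_3>0\}$ admits no proper holomorphic map to any bounded symmetric domain.
\item The generalized Lax conjecture asserts that all hyperbolicity cones are spectrahedral. It holds for strictly hyperbolic polynomials \cite{KN}, and a counterexample is given in \cite{OA}. Corollary \ref{cor:spec} shows that the conjecture is not weakened by allowing proper holomorphic maps in place of linear ones.
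\item Even when $C$ is symmetric, the linear map in Theorem \ref{thm:main} need not be totally geodesic. Such embeddings occur among Ishi's matrix realizations of homogeneous Siegel domains \cite{Ishi}.
\end{enumerate}
\end{remark}

For Siegel domains of the second kind we prove the following. Its hypothesis holds for every irreducible bounded symmetric domain of rank at least two.

\begin{theorem}\label{thm:second}
Let $C$ be a cone without facets and let $p\ge q$. There exists a proper holomorphic map $D(C,H)\to\DI_{p,q}$ if and only if, for some $k\le q$, there are a Hermitian pencil $L$ of size $k$ for $C$ and complex linear maps $M_1:\C^l\to M(p-k,k;\C)$, $M_2:\C^l\to M(k,q-k;\C)$ with
\begin{equation}\label{eq:levi}
L(H(w,w))=M_1(w)^*M_1(w)+M_2(w)M_2(w)^*\quad\forall\;w\in\C^l.
\end{equation}
\end{theorem}

Let $\deg C\le\infty$ be the least degree of a nonzero polynomial vanishing on $\partial C$. For a symmetric cone it equals the rank. Our last theorem extends Tsai's theorem to cones with no symmetry.

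\begin{theorem}\label{thm:rigid}
Let $f:T_C\to\Omega$ be a proper holomorphic map to a bounded symmetric domain.
\begin{enumerate}
\item We have $d:=\deg C\le\rank\Omega$.
\item Suppose that $C$ has no facets and $\Omega=\DI_{p,d}$, $p\ge d$. Then there are $\Phi\in\mathrm{Aut}(\Omega)$ and a Hermitian pencil $L$ of size $d$ for $C$ such that
\[ \Phi\circ f(z)=\begin{bmatrix}(L(z)-iI_d)(L(z)+iI_d)^{-1}\\ {\bf 0}\end{bmatrix}. \]
\end{enumerate}
\end{theorem}

For example, let $C\subset\R^3$ be the hyperbolicity cone of a smooth plane curve of degree $d\ge2$. The proper holomorphic maps $T_C\to\DI_{d,d}$ are then given by the definite Hermitian determinantal representations of the curve, which were classified by Vinnikov \cite{Vin}. Blaschke products show that facets must be excluded in (2), and the maps $\operatorname{diag}(f,g)$ show that the rank cannot be raised.

In the proof of Theorem \ref{thm:main}, we first take limits of $f$ on the half-planes that fill $\partial T_C$, following Mok-Tsai \cite{MT}. As in \cite{MT,Ng,Chan}, we then use moduli maps, which here record the linear span of the image of a complex line. In those works the moduli maps are extended by Hartogs-type theorems on spaces of symmetric subdomains. Our key observation is that they are rational for \emph{every} holomorphic map, in all directions outside finitely many hyperplanes (Proposition \ref{prop:rational}). This forces certain components of $f$ to have angular derivatives at almost every point of $\R^n$, and these derivatives form the required linear map. The argument works for arbitrary convex targets (Theorem \ref{thm:convex}). The excluded directions account for finitely many facets, near which $f$ may be very irregular. We treat these facets by a Helly property of boundary components.

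\section{Preliminaries}
Theorem \ref{thm:main} is trivial for $n=1$, so we assume $n\ge2$. We fix $e\in C$ and write $\HH$ for the upper half-plane. Harnack's inequality states that a positive harmonic function $u$ on $\HH$ satisfies
\begin{equation}\label{eq:harnack}
u(it)\ge t\,u(i),\qquad 0<t\le1.
\end{equation}

Let $D\subset\C^m$ be a convex domain and $b\in\partial D$. The \emph{normal cone} $N_b$ is the set of complex affine functions $\xi$ with $\xi(b)=0$ and $\im\xi\ge0$ on $D$. It is a nonzero closed convex cone containing no line, and $\im\xi>0$ on $D$ when $\xi\ne0$. The face of $N_b$ generated by a subset consists of the $\xi\in N_b$ such that $\sigma-\xi\in N_b$ for some nonnegative combination $\sigma$ of elements of the subset. It is closed, and finitely many of these elements already generate it.

\subsection{Boundary values}
Let $\mathcal B$ be the algebra of quotients $g_1/g_2$, where $g_1,g_2$ are bounded holomorphic functions on $T_C$ and $g_2$ has no zeros. It contains every holomorphic function with positive imaginary part. A convex domain containing no complex line lies in $\HH^m$ after an affine change of coordinates. Hence the components of a holomorphic map from $T_C$ to such a domain belong to $\mathcal B$.

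\begin{lemma}\label{lem:fatou}
Let $g\in\mathcal B$. All limits below are taken as $t\to0^+$.
\begin{enumerate}
\item For almost every $x\in\R^n$, $g(x+tz)$ converges locally uniformly in $z\in T_C$ to a number $g(x)$. If $g\not\equiv0$, then $g(x)\ne0$ almost everywhere.
\item Let $y\in\overline C\smallsetminus\{0\}$. For almost every $x$, the limit
\[ g_{x,y}(\tau):=\lim g(x+\tau y+ite) \]
exists locally uniformly in $\tau\in\HH$. Moreover, $g_{x,y}(s+it)\to g(x+sy)$ for $s=0$ and for almost every $s\in\R$.
\item Let $g$ be bounded, and let $F$ be a facet in the hyperplane $\{\ell=0\}$. For almost every $s\in\R$, $g(z+ite)$ converges locally uniformly on the tube $\{x+iy:\ell(x)=s,\ y\in\operatorname{relint}F\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
First let $g$ be bounded. The convergence in (1) is Fatou's theorem for tubes \cite[Chapter III]{SW}. The non-vanishing follows from the uniqueness theorem on the half-planes $x+\HH e$.

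For almost every line $x+\R y$, we have $g(x+sy+ite)\to g(x+sy)$ for almost every $s$. Apply the Poisson formula to $\tau\mapsto g(x+\tau y+ite)$ and use dominated convergence. This shows that $g_{x,y}$ exists and is the Poisson integral of $g(x+sy)$. The rest of (2) follows from the theorems of Fatou and Fubini.

For (3), fix $y\in\operatorname{relint}F$. For almost every $s$, (2) gives convergence at $x+iy$ for almost every $x$ with $\ell(x)=s$. These points form a set of uniqueness in the tube, so Montel's theorem applies.

If $g=g_1/g_2$, then for almost every $x$ we have $g_2(x)\neq0$ and $(g_2)_{x,y}\not\equiv0$. By Hurwitz's theorem $(g_2)_{x,y}$ has no zeros, so (1) and (2) pass to the quotient.
\end{proof}

\subsection{Bounded symmetric domains}
We refer to \cite{Loos,FK} for the facts recalled here. Realize $\Omega$ as the unit ball of a positive Hermitian Jordan triple system $\mathcal Z$, in which tripotents satisfy $\{c,c,c\}=c$. Let $(\cdot|\cdot)$ be the invariant inner product for which minimal tripotents have length one. A tripotent $c$ has Peirce spaces $\mathcal Z_1(c)$, $\mathcal Z_{1/2}(c)$, $\mathcal Z_0(c)$. The first is the complexification of a Euclidean Jordan algebra $A(c)$ with unit $c$, whose closed cone of squares we denote by $A_+(c)$. We write $c'\le c$ if $c'$ is an idempotent of $A(c)$. If $c$ is maximal, then $A(c)$ has the rank of $\Omega$ and the interior of $A_+(c)$ is isomorphic to $C_\Omega$.
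\begin{enumerate}
\item[(J1)] The boundary $\partial\Omega$ is the disjoint union of the boundary components $c+(\Omega\cap\mathcal Z_0(c))$, $c\ne0$. A holomorphic map from a connected manifold to $\partial\Omega$ takes values in one of them. Their closures are the faces
\[ K_c=c+(\overline\Omega\cap\mathcal Z_0(c))=\{z\in\overline\Omega:(z|c)=(c|c)\}. \]
\item[(J2)] At a point $b$ of the component of $c$, the cone $N_b$ consists of the functions $z\mapsto i(c-z|a)$ with $a\in A_+(c)$. The common zero set in $\overline\Omega$ of their imaginary parts is $K_c$. The faces of $A_+(c)$ are the cones $A_+(c')$, $c'\le c$.
\item[(J3)] The Bergman operator $B(z,w)a=a-2\{z,w,a\}+\{z,\{w,a,w\},z\}$ is invertible for $z\in\Omega$, $w\in\overline\Omega$. It is the inverse of the differential of the quasi-inverse map $z\mapsto z^w$. If $z,w\in K_c$, the Peirce rules give $B(z,w)c=0$.
\end{enumerate}

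The next lemma expresses the fact that the Tits building is a flag complex. We include a proof.

\begin{lemma}\label{lem:helly}
Finitely many faces $K_c$ which intersect pairwise have a common point.
\end{lemma}
\begin{proof}
If $c=\sum c_j$ with the $c_j$ orthogonal and minimal, then $K_c=\bigcap K_{c_j}$. So we may assume that all the tripotents are minimal. For minimal $c$, consider the vector field
\[ X_c(z):=iB(z,c)c=i\bigl(c-2\{c,c,z\}+\{z,c,z\}\bigr). \]
It is complete on $\Omega$, and its flow preserves $\overline\Omega$. It vanishes on $K_c$, and $(X_c(z)|c)=i(1-(z|c))^2$. Thus its zero set in $\overline\Omega$ is exactly $K_c$.

If $K_c$ meets $K_{c'}$, then $c,c'\le u$ for some tripotent $u$, and $X_c=iB(z,u)c$, $X_{c'}=iB(z,u)c'$. By (J3), the map $z\mapsto z^u$ transforms both fields into constant ones, so they commute.

Suppose by induction that $K:=K_{c_1}\cap\dots\cap K_{c_{j-1}}$ is nonempty. It is compact, convex and invariant under the flow of $X_{c_j}$. By Brouwer's theorem, the maps of this flow at the times $2^{-\nu}$ have nonempty fixed sets in $K$. These sets are compact and decreasing, and a common point is a zero of $X_{c_j}$.
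\end{proof}

For type-$\mathrm I$ domains, we give $V:=\C^q\oplus\C^p$ the Hermitian form $\langle\cdot,\cdot\rangle$ associated with $|v|^2-|v'|^2$, linear in the first argument. The graph $E_Z:=\{(v,Zv):v\in\C^q\}$ identifies $\DI_{p,q}$ with the set of positive $q$-planes in $V$.

\begin{lemma}\label{lem:hopf}
Let $g:\HH\to\DI_{p,q}$ be holomorphic. Let $t\mapsto v(t)\in V$ be continuous at $0$, with $v(0)\ne0$ and $v(t)\in E_{g(it)}$ for small $t>0$. Then $\langle v(t),v(t)\rangle\ge\varepsilon t$ for some $\varepsilon>0$ and all small $t>0$.
\end{lemma}
\begin{proof}
Applying \eqref{eq:harnack} to $1-\operatorname{Re}(u_1^*gu_2)$, for unit vectors $u_1,u_2$, gives $1-\|g(it)\|\ge t(1-\|g(i)\|)$. The first component of $v(t)$ is the longer one, so its length is bounded below.
\end{proof}

\section{Rationality of moduli maps}\label{sec:moduli}
Let $U\subset\C^n$ be a convex domain, let $f:U\to\C^m$ be holomorphic, and put $\phi:=(1,f)$. For $y\in\C^n$ write $\partial_y:=\sum y_j\,\partial/\partial z_j$ and
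\[ W_k(z,y):=\phi(z)\wedge\partial_y\phi(z)\wedge\dots\wedge\partial_y^{k-1}\phi(z). \]
This is a homogeneous polynomial of degree $k(k-1)/2$ in $y$. Let $\rho=\rho(y)$ be the largest $k$ with $W_k(\cdot,y)\not\equiv0$. Suppose that $W_\rho(z,y)\neq0$. By the Wronskian criterion, $\phi(U\cap(z+\C y))$ spans a $\rho$-dimensional subspace $S_y(z)\subset\C^{m+1}$ with Pl\"ucker vector $W_\rho(z,y)$. We call the meromorphic map $S_y$ from $U$ to the Grassmannian the \emph{moduli map of $f$ in the direction $y$}. It is constant on the lines of direction $y$, and $\phi(z)\in S_y(z)$ wherever it is holomorphic.

\begin{proposition}\label{prop:rational}
There is a finite union of hyperplanes through $0\in\C^n$ such that $S_y$ is rational for every $y$ outside it.
\end{proposition}
\begin{proof}
For $1\le k\le m+1$, the set
\[ Y_k:=\{y:\rho(y)\le k\}=\{y:W_{k+1}(z,y)=0\ \ \forall\;z\in U\} \]
is an algebraic cone. Choose finitely many hyperplanes containing all those irreducible components of the $Y_k$ which do not span $\C^n$. Let $y_0$ lie outside these hyperplanes, put $\rho:=\rho(y_0)$, and let $Y$ be an irreducible component of $Y_\rho$ through $y_0$. Then $Y$ spans $\C^n$.

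Let $P,Q$ be two coordinates of $W_\rho$ with $Q(\cdot,y_0)\not\equiv0$, and put $\theta:=P/Q$. We must prove that $\theta(\cdot,y_0)$ is rational. If $y\in Y$ and $Q(z,y)\ne0$, then $\rho(y)=\rho$, so
\begin{equation}\label{eq:invariance}
\theta(z+\tau y,y)=\theta(z,y)\quad\text{for small }\tau.
\end{equation}
Choose $z_0$ with $Q(z_0,y_0)\neq0$. The smooth points $y\in Y$ with $Q(z_0,y)\ne0$ are Zariski dense in $Y$, so they include a basis $y_1,\dots,y_n$ of $\C^n$. A holomorphic function on a polydisc that is rational in each variable separately is rational \cite[Chapter IX]{BM}. Hence it suffices to show that $\tau\mapsto\theta(z+\tau y_j,y_0)$ is rational for each $j$ and each $z$ near $z_0$. We take $j=1$.

Let $u\mapsto y(u)$ be a local parametrization of $Y$ with $y(0)=y_1$. By \eqref{eq:invariance}, for small $\tau$ and $u$,
\[ \theta(z+\tau y_1,y(u))=\theta\bigl(z+\tau(y_1-y(u)),y(u)\bigr)=\sum_\alpha c_\alpha(\tau)u^\alpha. \]
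Since $y_1-y(u)$ vanishes at $u=0$, each $c_\alpha$ is a \emph{polynomial} in $\tau$. Consider the equation
\begin{equation}\label{eq:linear}
P'(y(u))=Q'(y(u))\sum_\alpha c_\alpha(\tau)u^\alpha
\end{equation}
for a pair $(P',Q')$ of homogeneous polynomials of degree $\rho(\rho-1)/2$ in $y$. It is a linear system in finitely many unknowns, with coefficients in $\C[\tau]$. Choose a basis of its solutions over $\C(\tau)$ with entries in $\C[\tau]$. For all but finitely many $\tau$, this basis specializes to a basis of the complex solutions.

For small $\tau$, the pair $(P,Q)(z+\tau y_1,\cdot)$ solves \eqref{eq:linear}, and $Q(z+\tau y_1,y_0)\ne0$. Hence some element $(P'_\tau,Q'_\tau)$ of the basis satisfies $Q'_\tau(y_0)\not\equiv0$. The identity
\[ P'_\tau(y)\,Q(z+\tau y_1,y)=Q'_\tau(y)\,P(z+\tau y_1,y) \]
holds for $y\in Y$ near $y_1$, and so on all of the irreducible variety $Y$. Taking $y=y_0$ gives $\theta(z+\tau y_1,y_0)=P'_\tau(y_0)/Q'_\tau(y_0)$, which is rational in $\tau$.
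\end{proof}

The rational extension of a moduli map describes the boundary values of $f$.

\begin{lemma}\label{lem:match}
Let $U=T_C$, and suppose that the components of $f$ lie in $\mathcal B$. Let $y\in\overline C\smallsetminus\{0\}$ be such that $S_y$ is rational. Then for almost every $x\in\R^n$, the map $S_y$ is holomorphic at $x$ and
\[ S_y(x)=\spn\{(1,f_{x,y}(\tau)):\tau\in\HH\}. \]
\end{lemma}
\begin{proof}
The indeterminacy set of $S_y$ is invariant under translation by $\C y$ and meets $\R^n$ in a null set. For $x$ outside it and small $t$, we have $\phi(x+\tau y+ite)\in S_y(x+ite)$. Letting $t\to0$ shows that the span is contained in $S_y(x)$.

Choose $z_0\in T_C$ with $W_\rho(z_0,y)\ne0$. There are $\tau_1,\dots,\tau_\rho\in\HH$ such that the vectors $\phi(z_0+\tau_jy)$ are independent. So some $\rho\times\rho$ minor of the matrix with columns $\phi(z+\tau_jy)$ is a nonzero element of $\mathcal B$. By Lemma \ref{lem:fatou}(1), its boundary value is nonzero for almost every $x$. For such $x$ the vectors $(1,f_{x,y}(\tau_j))$ are independent, and the dimensions agree.
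\end{proof}

\section{On proper holomorphic maps to convex domains}\label{sec:convex}
Let $D\subset\C^m$ be a convex domain containing no complex line, and let $f:T_C\to D$ be a proper holomorphic map. By Proposition \ref{prop:rational}, there is a nonempty finite union $\mathcal H$ of hyperplanes through $0\in\R^n$ such that $S_y$ is rational for $y\in\R^n\smallsetminus\mathcal H$. Let $F_1,\dots,F_k$, $k\ge0$, be the facets contained in $\mathcal H$. Write $F_j=\overline C\cap\{\ell_j=0\}$, with $\ell_j$ linear and positive on $C$. Choose a countable dense subset $\{y_\nu\}$ of $\partial C\smallsetminus\mathcal H$, which may be empty. A nonempty open subset of $\partial C$ contained in a hyperplane lies in a facet. Hence
\begin{equation}\label{eq:dense}
\{y_\nu\}\cup F_1\cup\dots\cup F_k\ \text{ is dense in }\partial C.
\end{equation}

Fix $y\in\partial C\smallsetminus\{0\}$. For almost every $x$, properness gives $f(x)\in\partial D$ and $f_{x,y}(\HH)\subset\partial D$. Let $N(x,y)$ be the normal cone of $D$ at $f_{x,y}(i)$. By the minimum principle, each $\xi\in N(x,y)$ vanishes on $f_{x,y}(\HH)$, and therefore at $f(x)$. Thus
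\[ \{0\}\neq N(x,y)\subset N_{f(x)}. \]
Let $\mathcal F_x$ be the face of $N_{f(x)}$ generated by all the $N(x,y_\nu)$.

\begin{theorem}\label{thm:convex}
For almost every $x\in\R^n$, there is a linear map $\xi\mapsto\Lambda_\xi$ from the real span of $\mathcal F_x$ to $(\R^n)^*$ such that
\begin{equation}\label{eq:cone}
C=\bigl\{y\in\R^n:\ \Lambda_\xi(y)>0\ \ \forall\;\xi\in\mathcal F_x\smallsetminus\{0\},\quad \ell_1(y)>0,\dots,\ell_k(y)>0\bigr\}.
\end{equation}
\end{theorem}
\begin{proof}
Fix $x$ for which Lemmas \ref{lem:fatou} and \ref{lem:match} hold for all the $y_\nu$, and put $b:=f(x)$. We regard affine functions on $\C^m$ as linear forms on $\C^{m+1}$.

\emph{Step 1: the generators of $\mathcal F_x$.} Let $y=y_\nu$ and $\xi\in N(x,y)$. By Lemma \ref{lem:match}, $\xi$ annihilates $S_y(x)$. The map $S_y$ is holomorphic near $x$ and constant in the direction $y$. So $\xi$ extends to a holomorphic family $\xi_z$, for $z\in\C^n$ near $x$, such that
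\[ \xi_x=\xi,\qquad\partial_y\xi_z=0,\qquad\xi_z|_{S_y(z)}=0. \]
In particular, $\xi_z(f(z))=0$ for $z\in T_C$ near $x$. Therefore, locally uniformly in $\zeta\in T_C$,
\begin{equation}\label{eq:julia}
\frac{\xi(f(x+t\zeta))}{t}=\frac{\xi_x-\xi_{x+t\zeta}}{t}\bigl(f(x+t\zeta)\bigr)\longrightarrow\lambda_\xi(\zeta):=-(\partial_\zeta\xi_z)|_{z=x}(b).
\end{equation}
The function $\lambda_\xi$ is complex linear, and $\lambda_\xi(y)=0$. Since $\im\lambda_\xi\ge0$ on $T_C$, it is real on $\R^n$.

\emph{Step 2: the whole face.} For $\xi\in\spn\mathcal F_x$, consider the pluriharmonic functions
\[ u_{\xi,t}(\zeta):=t^{-1}\im\xi(f(x+t\zeta)),\qquad\zeta\in T_C. \]
If $\xi\in\mathcal F_x$, then $0\le u_{\xi,t}\le u_{\sigma,t}$ for a finite sum $\sigma$ of elements of the $N(x,y_\nu)$. By \eqref{eq:julia}, $u_{\sigma,t}$ converges locally uniformly to $\lambda(\im\zeta)$ for some real linear form $\lambda$. Applying this to a basis of $\spn\mathcal F_x$ contained in $\mathcal F_x$, we find a sequence $t_j\to0$ such that $u_{\xi,t_j}$ converges for all $\xi\in\spn\mathcal F_x$. The limit $u_\xi$ is pluriharmonic and depends linearly on $\xi$.

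Let $\xi\in\mathcal F_x$, and write $u_\xi=\im G$ with $G$ holomorphic on $T_C$. We have
\begin{equation}\label{eq:dominated}
0\le\im G(\zeta)\le\lambda(\im\zeta).
\end{equation}
Let $x'\in\R^n$ and $y\in C$. The nonnegative harmonic function $\im G(x'+\tau y)$ on $\HH$ is dominated by a multiple of $\im\tau$, so it is itself a multiple of $\im\tau$. Thus $\partial_y^2G=0$ on $\R^n+iy$, and hence on $T_C$. Since $y\in C$ is arbitrary, $G$ is affine. By \eqref{eq:dominated}, $u_\xi(\zeta)=\Lambda_\xi(\im\zeta)$ for a linear form $\Lambda_\xi$. This defines $\Lambda$.

\emph{Step 3: the cone.} If $\xi\in\mathcal F_x\smallsetminus\{0\}$ and $y\in C$, then \eqref{eq:harnack} gives
\[ \Lambda_\xi(y)\ge\im\xi(f(x+iy))>0. \]
So the right side of \eqref{eq:cone} contains $C$. It is convex, and it is open because $\mathcal F_x$ has a compact base. It does not meet the $F_j$. It contains no $y_\nu$, since $\Lambda_\xi(y_\nu)=\lambda_\xi(y_\nu)=0$ for $\xi\in N(x,y_\nu)$. By \eqref{eq:dense} it does not meet $\partial C$. Being connected, it equals $C$.
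\end{proof}

\begin{corollary}\label{cor:convex}\text{}
\begin{enumerate}
\item If $T_C$ admits a proper holomorphic map to a semialgebraic convex domain containing no complex line, then $C$ is semialgebraic.
\item Let $C$ have no facets and let $C'$ be a homogeneous cone. Then $T_C$ admits a proper holomorphic map to a Siegel domain $D(C',H')$ if and only if $C$ is a linear section of $C'$.
\end{enumerate}
\end{corollary}
\begin{proof}
In (1), the cone $N_{f(x)}$ is semialgebraic, and so is $\mathcal F_x=N_{f(x)}\cap\spn\mathcal F_x$. The claim follows from \eqref{eq:cone}.

In (2), only necessity needs proof. An affine automorphism of $D(C',H')$ moves $f(x)$ to a point $(iv,0)$ with $v\in\partial C'$. The normal cone there consists of the functions $(z,w)\mapsto\alpha(z)$, where $\alpha$ lies in the closed dual cone $C'^*$ and $\alpha(v)=0$. So $\mathcal F_x$ is a face of the homogeneous cone $C'^*$. By Gouveia-Ito-Louren\c co \cite{GIL}, every face of a closed homogeneous cone is exposed, and is the image of the cone under a linear projection. Let $\pi$ be such a projection onto $\mathcal F_x$, and let $v'\in\overline{C'}$ satisfy $\mathcal F_x=C'^*\cap v'^\perp$. Choose a linear form $\lambda$ positive on $C$, and define $L$ by
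\[ \alpha(Ly):=\Lambda_{\pi\alpha}(y)+\lambda(y)\alpha(v'). \]
This is positive for $y\in C$ and $\alpha\in C'^*\smallsetminus\{0\}$, and it equals $\Lambda_\alpha(y)$ for $\alpha\in\mathcal F_x$. By \eqref{eq:cone} with $k=0$, we get $L^{-1}(C')=C$.
\end{proof}

We do not know whether the homogeneity of $C'$ can be dropped in (2).

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
Sufficiency was noted in the introduction. Let $f:T_C\to\Omega$ be proper and holomorphic, and keep the notation of Section \ref{sec:convex}. It remains to show that $C_\Omega$ has room for the $k$ inequalities $\ell_j>0$.

For $y\in\partial C\smallsetminus\{0\}$, let $K(x,y)$ be the closure of the boundary component containing $f_{x,y}(\HH)$. By (J2), it is the common zero set in $\overline\Omega$ of the functions $\im\xi$, $\xi\in N(x,y)$. Choose $y^j\in\operatorname{relint}F_j$. By Lemma \ref{lem:fatou}(3) and (J1), there are faces $K_j(s)$, defined for almost every $s\in\R$, such that
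\begin{equation}\label{eq:Kj}
f(x)\in K(x,y^j)=K_j(\ell_j(x))\quad\text{for almost every }x.
\end{equation}

\begin{lemma}\label{lem:null}
The set $\mathcal S_j$ of those $s$ for which $K_j(s)$ meets $K_j(s')$ for almost every $s'$ is a null set.
\end{lemma}
\begin{proof}
Suppose not. Among the nonempty finite sets $J\subset\mathcal S_j$ for which $K:=\bigcap_{s\in J}K_j(s)$ is nonempty, choose one with $\dim K$ minimal. For almost every $s'$, the face $K_j(s')$ meets each $K_j(s)$, $s\in J$. By Lemma \ref{lem:helly} it then meets $K$. If moreover $s'\in\mathcal S_j$, the face $K\cap K_j(s')$ of $K$ has the same dimension as $K$, so $K\subset K_j(s')$.

Fix $w\in K$. We have shown that $w\in K_j(s')$ for a non-null set of $s'$. By \eqref{eq:Kj}, (J3) and Fubini's theorem, $\det B(f(x),w)=0$ on a set of positive measure in $\R^n$. But $\det B(f(\cdot),w)$ is a bounded holomorphic function on $T_C$ without zeros. This contradicts Lemma \ref{lem:fatou}(1).
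\end{proof}

\begin{lemma}\label{lem:independent}
For almost every $x$ and every $j$, the cone $N(x,y^j)$ is not contained in the face of $N_{f(x)}$ generated by $\mathcal F_x$ and the cones $N(x,y^i)$, $i\neq j$.
\end{lemma}
\begin{proof}
Let $y$ be one of the vectors $y_\nu$ or $y^i$, $i\ne j$. Then $\ell_j(y)\neq0$. By Lemma \ref{lem:fatou}(2) and \eqref{eq:Kj}, for almost every $x$ we have
\[ f(x+sy)\in K(x,y)\cap K_j(\ell_j(x)+s\ell_j(y))\quad\text{for almost every }s. \]
Hence $K(x,y)$ meets $K_j(s')$ for almost every $s'$. Fix $x$ for which this holds for all such $y$, and for which $\ell_j(x)\notin\mathcal S_j$. By Lemma \ref{lem:null}, almost every $x$ qualifies.

Suppose that $N(x,y^j)$ lies in the face generated by the $N(x,y)$ with $y$ in a finite set $J$ of these vectors. Then $J\ne\varnothing$, and
\[ f(x)\in\bigcap_{y\in J}K(x,y)\subset K(x,y^j)=K_j(\ell_j(x)). \]
By Lemma \ref{lem:helly}, $K_j(s')$ meets $\bigcap_{y\in J}K(x,y)$ for almost every $s'$. It follows that $\ell_j(x)\in\mathcal S_j$, a contradiction.
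\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:main}}]
Fix $x$ as in Theorem \ref{thm:convex} and Lemma \ref{lem:independent}. By (J2), we may identify $N_{f(x)}$ with $A_+(c)$ and $\mathcal F_x$ with $A_+(c_0)$, where $c_0\le c$. Let $u\ge c$ be a maximal tripotent. Define $L_0:\R^n\to A(c_0)$ by $(L_0y|a)=\Lambda_a(y)$. Since $A_+(c_0)$ is self-dual, \eqref{eq:cone} becomes
\begin{equation}\label{eq:L0}
C=\{y:L_0y\in\operatorname{int}A_+(c_0),\ \ell_1(y)>0,\dots,\ell_k(y)>0\},
\end{equation}
the interior being taken in $A(c_0)$.

Adjoin $N(x,y^1),\dots,N(x,y^k)$ successively to $\mathcal F_x$. By Lemma \ref{lem:independent}, the faces so generated increase strictly, and hence so do their ranks. Therefore
\[ \rank c_0+k\le\rank c\le\rank u. \]
So we can write $u=c_0+c_1+\dots+c_k+c'$ as a sum of orthogonal idempotents of $A(u)$ with $c_1,\dots,c_k$ nonzero. Choose a linear form $\lambda$ positive on $C$, and put
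\[ Ly:=L_0y+\sum_{j=1}^k\ell_j(y)c_j+\lambda(y)c'. \]
By \eqref{eq:L0}, $Ly$ lies in the interior of $A_+(u)$ if and only if $y\in C$. Thus $C$ is a linear section of $C_\Omega$.
\end{proof}

\section{Siegel domains of the second kind}
\begin{proof}[Proof of Theorem {\rm\ref{thm:second}}]
Suppose first that \eqref{eq:levi} holds. Write $V=\C^k\oplus\C^k\oplus\C^{q-k}\oplus\C^{p-k}$ in such a way that the form is $\im(v_1^*v_2)+|v_3|^2-|v_4|^2$. Every positive $q$-plane is a graph over the coordinates $(v_1,v_3)$. Consider the graph given by
\[ v_2=L(z)v_1+2iM_2(w)v_3,\qquad v_4=M_1(w)v_1. \]
On it the form equals
\[ v_1^*L\bigl(\im z-H(w,w)\bigr)v_1+|v_3+M_2(w)^*v_1|^2. \]
So the graph is positive exactly when $(z,w)\in D(C,H)$. Its matrix is an injective linear function of $(z,w)$, and we obtain a proper embedding.

Conversely, let $f:D(C,H)\to\DI_{p,q}$ be proper and holomorphic. Put
\[ D':=D(C,H)\cap\{|w|<1\},\qquad\Sigma:=\{(x+iH(w,w),w):x\in\R^n,\ |w|<1\}. \]

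\emph{Step 1: moduli maps with a parameter.} Define $W_k$, $\rho(y)$ and $S_y(z,w)$ on $D'$ as in Section \ref{sec:moduli}, using the lines of direction $(y,0)$. The proof of Proposition \ref{prop:rational} applies with $w$ as a parameter. For $y$ outside finitely many hyperplanes, it shows that each quotient $P/Q$ of Pl\"ucker coordinates of $S_y$ is rational in $z$ for all $w$ in a nonempty open set.

The domain $D'$ contains $U_1\times\{|w|<1\}$ for some ball $U_1\subset\C^n$. Consider the equation $P(z,w)Q'(z)=Q(z,w)P'(z)$ for polynomials $P',Q'$ of degree at most $N$. Expanding in $z$ at the center of $U_1$ turns it into a linear system with coefficients holomorphic on $\{|w|<1\}$. The set of $w$ for which there is a nonzero solution is analytic. By Baire's theorem, it is the whole ball for some $N$. Cramer's rule then gives a nonzero solution holomorphic in $w$. Hence $S_y$ extends meromorphically to $\C^n\times\{|w|<1\}$.

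As $C$ has no facets, we may choose such directions $y_\nu$ forming a countable dense subset of $\partial C\smallsetminus\{0\}$.

\emph{Step 2: an isotropic bundle.} For $y=y_\nu$, define
\begin{align*}
E_y^-&:=\{(v,v')\in V:Zv=\lambda v'\ \ \forall\;(\lambda,Z)\in S_y\},\\
E_y^+&:=\spn\{(\lambda v,Zv):(\lambda,Z)\in S_y,\ v\in\C^q\}.
\end{align*}
These are the intersection and the sum of the planes $E_Z$ with $(1,Z)\in S_y$. They form meromorphic families of subspaces of $V$, constant in the direction $(y,0)$. Put $E^-:=\sum_\nu E^-_{y_\nu}$ and $E^+:=\bigcap_\nu E^+_{y_\nu}$. Finitely many terms suffice generically, so these families are also meromorphic. On $D'$ they satisfy
\begin{equation}\label{eq:sandwich}
E^-\subset E_f\subset E^+.
\end{equation}

Let $y=y_\nu$. For almost every $w$, Lemma \ref{lem:match} applies to the proper map $z\mapsto f(z+iH(w,w),w)$ on $T_C$. Each of its limit half-planes in the direction $y$ lies in a boundary component. So there are $v,v'$ with $|v|=|v'|\neq0$ such that $Zv=v'$ and $Z^*v'=v$ for all $Z$ on the half-plane. This means that
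\begin{equation}\label{eq:contact}
E_y^-\cap(E_y^+)^\perp\ne0\quad\text{almost everywhere on }\Sigma.
\end{equation}

A proper complex analytic subset meets $\Sigma$ in a null set. We may thus choose $o\in\Sigma$ at which all these families have their generic ranks and are holomorphic, at which \eqref{eq:contact} holds for all $\nu$, and near which
\[ R:=E^-\cap(E^+)^\perp \]
is a real analytic vector bundle over $\Sigma$. Let $k$ be its rank. By \eqref{eq:sandwich} and continuity, $E^-\perp(E^+)^\perp$ near $o$, so $R$ is totally isotropic. For the same reason, $E^-(o)$ is positive semidefinite of dimension at most $q$, and $E^+(o)^\perp$ is negative semidefinite of dimension at most $p$.

\emph{Step 3: the pencil.} For $y\in\R^n$, let $T_y$ be the derivative along the translation by $(y,0)$. For a real analytic section $v$ of $R$, put
\[ L(y)[v]:=i\langle T_yv,v\rangle(o). \]
Since $R$ is totally isotropic, this is a Hermitian form in $v(o)$. It is linear in $y$. With $w$ fixed, $v$ extends holomorphically in $z$ as a section of $E^-$, and
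\[ \langle v,v\rangle\bigl(o+(ity,0)\bigr)=2tL(y)[v]+O(t^2). \]
By \eqref{eq:sandwich} and Lemma \ref{lem:hopf}, $L(y)$ is positive definite for $y\in C$. A nonzero vector in the space \eqref{eq:contact} at $o$ gives a constant section of $R$ along the real line through $o$ of direction $y_\nu$. So $L(y_\nu)$ is not positive definite. As in Step 3 of the proof of Theorem \ref{thm:convex}, it follows that $L$ is a Hermitian pencil of size $k$ for $C$.

\emph{Step 4: the Levi form.} Take $H$ to be linear in its first argument. For $\omega\in\C^l$, the holomorphic tangent vectors
\[ X:=\omega\cdot\partial/\partial w+2iH(\omega,w)\cdot\partial/\partial z \]
form a vector field on $\Sigma$, and $[X,\overline X]=-2iT_{H(\omega,\omega)}$. The bundle $E^-$ is holomorphic and $(E^+)^\perp$ is antiholomorphic. Hence a section $v$ of $R$ satisfies $\overline Xv\in E^-$ and $Xv\in(E^+)^\perp$. In particular, $\langle\overline Xv,v\rangle=\langle Xv,v\rangle=0$. Differentiate the first identity by $X$ and the second by $\overline X$, and subtract. At $o$ this gives
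\begin{equation}\label{eq:levi2}
2L(H(\omega,\omega))[v]=\langle\overline Xv,\overline Xv\rangle-\langle Xv,Xv\rangle.
\end{equation}
The space $R(o)$ lies in the kernel of the form on both $E^-(o)$ and $E^+(o)^\perp$. The form therefore has rank at most $q-k$ on the first space and at most $p-k$ on the second. Modulo $R(o)$, the vectors $\overline Xv$ and $Xv$ are linear in $v(o)$, and are respectively antilinear and linear in $\omega$. So the two terms on the right of \eqref{eq:levi2} can be written as $2|M_2(\omega)^*v(o)|^2$ and $2|M_1(\omega)v(o)|^2$, with $M_1,M_2$ of the required sizes. This is \eqref{eq:levi}.
\end{proof}

\begin{remark}
The hypothesis on facets cannot be omitted from Theorem \ref{thm:second}. The ball $\mathbb B^{l+1}$ is a Siegel domain over a half-line, and for it \eqref{eq:levi} forces $l\le p+q-2$. However, $\mathbb B^{l+1}$ maps properly to every Stein manifold of dimension at least $2l+2$ \cite{DF}. For example, $\mathbb B^{18}$ maps properly to $\DI_{6,6}$.
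\end{remark}

\section{Rigidity in the least possible rank}
We now prove Theorem \ref{thm:rigid}. Let $L$ be given by Theorem \ref{thm:main}. The Jordan determinant of $Ly$ is a nonzero polynomial of degree $\rank\Omega$ that vanishes on $\partial C$. This proves (1).

Assume the hypotheses of (2). Let $h$ be a polynomial of degree $d$ vanishing on $\partial C$, and put $Y:=\{h=0\}\subset\C^n$. Then $h$ is homogeneous and square-free, and $Y$ is the Zariski closure of $\partial C$. Every irreducible component of $Y$ contains a nonempty open subset of $\partial C$. As $C$ has no facets, no component is a hyperplane. By Corollary \ref{cor:spec}, $h$ is a constant multiple of the determinant of a Hermitian pencil for $C$. So for $a\in C$ and $a'\in\R^n$, the polynomial $t\mapsto h(a'+ta)$ has $d$ real roots. For fixed $a$, they are distinct when $a'$ is Zariski general. We call such an $a'$ \emph{admissible}.

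\begin{lemma}\label{lem:rat}
The map $f$ is rational, and $f(x)^*f(x)=I_d$ for almost every $x\in\R^n$. For every $y\in Y$ and $z\in T_C$, the matrices $\partial_y^jf(z)$, $j\ge1$, have a nonzero common kernel.
\end{lemma}
\begin{proof}
In \eqref{eq:L0} we have $k=0$, so $\rank c_0\ge\deg C=d$. Hence, for almost every $x$, the point $b:=f(x)$ is a maximal tripotent and $\mathcal F_x=N_b$. The first statement means that $b^*b=I_d$. Each $K(x,y)$ has the form
\[ \{Z\in\overline\Omega:Zv=bv\ \ \forall\;v\in U_y\} \]
for a nonzero subspace $U_y\subset\C^d$. The equality $\mathcal F_x=N_b$ means that finitely many of the $U_{y_\nu}$ span $\C^d$.

By Lemma \ref{lem:match}, the intersection of the corresponding spaces $S_{y_\nu}(x)$ lies in $\C(1,b)$. For $z\in T_C$ near $x$, the intersection of the $S_{y_\nu}(z)$ therefore has dimension at most one, and so equals $\C(1,f(z))$. Since these moduli maps are rational, so is $f$.

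Let $y\in\partial C\smallsetminus\{0\}$. For almost every real $x$, the vector $f(x+\tau y)v$ is independent of $\tau$ when $v\in U_y$. So the last assertion holds at $(x,y)$. It amounts to the vanishing of minors that are rational in $z$ and polynomial in $y$. It therefore holds on $T_C\times Y$.
\end{proof}

Regard $E:=E_f$ as a rational map to the Grassmannian of $d$-planes in $V$. Let $\Psi:\C^n\to\bigwedge^dV$ be a polynomial Pl\"ucker vector for $E$ whose components have no common factor. Its zero set $I$ has codimension at least two. The plane $E(x)$ is totally isotropic for real $x\notin I$. Using the Hermitian form induced on $\bigwedge^dV$, put
\[ \Gamma(z,x):=\langle\Psi(z),\Psi(x)\rangle,\qquad z\in\C^n,\ x\in\R^n\smallsetminus I. \]
This is nonzero for $z\in T_C$, because $I_d-f(x)^*f(z)$ is invertible.

Let $x\in\R^n$ and $a\in C$. We call the line $x+\C a$ \emph{good} if its closure in $\mathbb P^n$ does not meet the closure of $I$. A general line through a given real point outside $I$ is good. A plane containing a good line meets $I$ in a finite set.

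Fix a good line and an admissible $a'$, and let $t_1,\dots,t_d$ be the roots of $h(a'+ta)$. On the plane $\Pi:=x+\C a+\C a'$ define
\[ s_j(x+sa+\alpha a'):=s-t_j\alpha. \]
The level lines of $s_j$ have the direction $\eta_j:=a'+t_ja\in Y$. The following splitting is in the spirit of the polydisc arguments of \cite{MT,Tsai}.

\begin{lemma}\label{lem:split}
There are polynomial maps $v_j:\C\to V\smallsetminus\{0\}$, $1\le j\le d$, whose images span mutually orthogonal nondegenerate subspaces $V_j$, such that
\[ \Psi(z)=v_1(s_1(z))\wedge\dots\wedge v_d(s_d(z))\quad\forall\;z\in\Pi. \]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:rat}, the matrices $\partial_{\eta_j}^\mu f(x+sa)$, $\mu\ge1$, have a common kernel vector $v(s)\neq0$ over the field $\C(s)$. Clear denominators and common factors in $(v(s),f(x+sa)v(s))$. This gives a nowhere vanishing polynomial map $v_j$ with $v_j(s_j(z))\in E(z)$ for $z\in\Pi\smallsetminus I$.

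For $i\neq j$, the functions $s_i,s_j$ are coordinates on the real part of $\Pi$, where $E$ is totally isotropic. Hence $v_i(s)\perp v_j(s')$ for real $s,s'$, and so $V_i\perp V_j$. Fix $s\in\HH$. The $d$ vectors $v_j(s)$ are positive and mutually orthogonal, so they span $E(x+sa)$. A vector in the kernel of the form on $V_j$ is isotropic and lies in the negative definite space $E(x+sa)^\perp$. It is therefore zero.

Thus the $V_j$ are nondegenerate and their sum is direct. The wedge product vanishes nowhere on $\Pi$, so $\Psi|_\Pi$ is a polynomial multiple of it. The multiplier has only finitely many zeros on $\Pi$, so it is constant. We absorb it into $v_1$.
\end{proof}

Put $\beta_j(s,s'):=\langle v_j(s),v_j(\overline{s'})\rangle$, a polynomial in $(s,s')$. For real $s'$, Lemma \ref{lem:split} gives
\begin{equation}\label{eq:product}
\Gamma(z,x+s'a)=\prod_{j=1}^d\beta_j(s_j(z),s'),\qquad z\in\Pi.
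\end{equation}

\begin{lemma}\label{lem:homog}
For every $x\in\R^n\smallsetminus I$, the polynomial $Q(z):=\Gamma(x+z,x)$ is homogeneous.
\end{lemma}
\begin{proof}
Suppose that $x+\C a$ is good and that $Q(sa)=0$ for some $s\ne0$. By \eqref{eq:product}, for each admissible $a'$ there is a $j$ such that $Q$ vanishes on $sa+\C\eta_j$. Hence the algebraic set $\{y\in Y:Q(sa+y)=0\}$ has Zariski dense image in $\C^n/\C a$. It therefore contains a component $Y'$ of $Y$, and $sa+Y'$ is a component of $\{Q=0\}$.

The translations preserving the cone $Y'$ form a linear subspace of $Y'$. Its dimension is at most $n-2$, since $Y'$ is not a hyperplane. The hypersurfaces $Y$ and $\{Q=0\}$ have finitely many components. So $sa$ lies in one of finitely many affine subspaces of dimension at most $n-2$, which depend only on $x$. Thus $a$ lies in a finite union of proper linear subspaces. For general $a\in C$, the polynomial $s\mapsto Q(sa)$ is consequently a monomial, and so $Q$ is homogeneous.
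\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:rigid}(2)}]
Fix a good line $x+\C a$, and let $a'$ be admissible. By Lemma \ref{lem:homog} and \eqref{eq:product}, for real $s'$ the polynomial $\beta_j(\cdot,s')$ has no root other than $s'$. Hence
\[ \beta_j(s,s')=\kappa_j(s')(s-s')^{m_j} \]
for a polynomial $\kappa_j$. Here $m_j\ge1$, as $v_j(s')$ is isotropic. By Hermitian symmetry, $\beta_j$ has the same degree in $s$ and in $s'$, so $\kappa_j$ is a nonzero constant. Now $\langle v_j(it),v_j(it)\rangle=\kappa_j(2it)^{m_j}$, and Lemma \ref{lem:hopf} gives $m_j=1$.

Since $V_j$ is nondegenerate, it follows that $v_j(s)=\omega_j+s\omega_j'$, where $\omega_j,\omega'_j$ are isotropic and $\langle\omega_j',\omega_j\rangle\neq0$. The spaces
\[ E_0:=\spn\{\omega_j\}=E(x),\qquad E_\infty:=\spn\{\omega'_j\}=\lim_{s\to\infty}E(x+sa) \]
do not depend on $a'$. They are totally isotropic, and their sum has signature $(d,d)$.

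For $z\in\Pi$, the plane $E(z)$ is the graph of the map $E_0\to E_\infty$ given by $\omega_j\mapsto s_j(z)\omega_j'$. This map is linear in $z-x$. For $z\in\C^n$ near $x$, write $E(z)$ as a graph over $E_0$ with values in $E_\infty\oplus(E_0\oplus E_\infty)^\perp$. The union of the planes $\Pi$ is Zariski dense in $\C^n$, so we may compare Taylor coefficients at $x$. We find that $E(z)$ is the graph of a map $E_0\to E_\infty$ which is linear in $z-x$ on all of $\C^n$.

By Witt's theorem, an isometry of $V=\C^d\oplus\C^d\oplus\C^{p-d}$ carries $E_0$ to $\{(v,-v,0)\}$ and $E_\infty$ to $\{(v,v,0)\}$. After applying it, we have
\[ E(z)=\bigl\{\bigl((L(z-x)+iI_d)v,\ (L(z-x)-iI_d)v,\ 0\bigr):v\in\C^d\bigr\} \]
for a linear map $L$. On this plane the form is $4\im(v^*L(z-x)v)$. So $L$ is Hermitian on $\R^n$ and positive definite on $C$. Since $f$ is proper, $L$ is nowhere positive definite on $\partial C$, and it is a Hermitian pencil for $C$. Finally, translation by the Hermitian matrix $L(x)$ is induced by an automorphism of $\DI_{p,d}$. Composing with it replaces $L(z-x)$ by $L(z)$, and $f$ has the stated form.
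\end{proof}

\end{document}
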